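\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,hmargin=2.5cm,vmargin=2.5cm]{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}

\title{On numbers not representable as $n+\tau(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\tau(n)$ be the number of divisors of $n$. We prove that the integers not of the form $n+\tau(n)$ have a natural density, which we determine and which exceeds $1/e$, and that the number of representations has a mixed Poisson limit law. Both facts follow from a Poisson approximation for the events $\Omega(m-h_i)=k_i$, valid for arbitrary distinct shifts $h_i$ up to any fixed power of the logarithm.
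\end{abstract}

\section{Introduction}

Let $f(n)$ be a multiplicative function with positive integer values which takes the same value $b\ge2$ at every prime. The main example is the divisor function $\tau(n)$; others are $\tau_k(n)$ for $k\ge3$ and $2^{\omega(n)}$. Put
\[
g(m)=|\{n: n+f(n)=m\}|,\qquad \Xi(N)=|\{m\le N: g(m)=0\}|.
\]
For additive functions equal to $1$ on primes, Kucheriaviy \cite{Ku} found $\gg N/\log\log N$ omitted values and conjectured that a positive proportion is omitted. For $f=\tau$, Gabdullin, Iudelevich and Luca \cite{GIL} proved that $0.06N\le\Xi(N)\le(1-c)N$ for some $c>0$ and all large $N$. Both lower bounds come from biases in residue classes. We find the asymptotics of $\Xi(N)$ and the whole limit distribution of $g(m)$.

The answer involves a function on the profinite integers $\widehat{\mathbb Z}$, which we equip with Haar probability measure. For an integer $y\ge2$ put
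\[
c_y(n)=\prod_{p\le y}f(p^{v_p(n)})\,b^{-v_p(n)}
\]
if $v_p(n)<y$ for all $p\le y$, and $c_y(n)=0$ otherwise. This depends only on $n$ modulo $Q_y=\prod_{p\le y}p^y$. Let
\[
\Lambda_y(m)=\sum_{c}\ \lim_{K\to\infty}\frac1K\,|\{K<k\le2K: c_y(m-cb^k)=c\}|,
\]
where $c$ runs over the nonzero values of $c_y$. The limits exist because $cb^k$ is eventually an integer and is eventually periodic modulo $Q_y$. By translation invariance, $\E\Lambda_y=\PP(c_y\ne0)$, and for $y'>y$ we have
\[
\E|\Lambda_y-\Lambda_{y'}|\le2\PP(c_y\ne c_{y'})\ll1/y.
\]
So $\Lambda_y$ converges in $L^1(\widehat{\mathbb Z})$ to a function $\Lambda\ge0$ with $\E\Lambda=1$.

\begin{theorem}\label{main}
For every $j\ge0$ the set $\{m:g(m)=j\}$ has natural density $\E(e^{-\Lambda}\Lambda^j/j!)>0$. In particular,
\[
\Xi(N)=(\delta_f+o(1))N,\qquad \delta_f=\E e^{-\Lambda}\ge1/e .
\]
For the divisor function, $\delta_\tau>0.3708>1/e$.
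\end{theorem}

For most $n$ we have $f(n)=c_y(n)b^{\Omega(n)}$, where $\Omega$ counts prime factors with multiplicity. So $g(m)$ essentially counts rare events of the form $\Omega(m-cb^k)=k$. We prove a Poisson law for general families of such events. Throughout, $m\sim x$ means $x<m\le2x$, and
\[
L=\log\log x,\qquad \varpi(k)=e^{-L}L^k/k!.
\]

\begin{theorem}\label{poisson}
Fix $A\ge1$ and integers $Q\ge1$, $j\ge0$. Let $h_1,\dots,h_J$ be distinct integers with $|h_i|\le(\log x)^A$. Let $k_1,\dots,k_J$ be non-negative integers among which no value occurs more than $A$ times, and put $\lambda=\sum_i\varpi(k_i)$. If $m$ is uniform among the integers $m\sim x$ with $m\equiv a\pmod Q$, then
\[
\PP\bigl(\Omega(m-h_i)=k_i\text{ for exactly $j$ indices }i\bigr)=e^{-\lambda}\frac{\lambda^j}{j!}+o(1)
\]
as $x\to\infty$, uniformly in $a$, $J$, $h_i$ and $k_i$.
\end{theorem}

The additive problem of \cite{Ku} corresponds to shifts which fill an interval. For $\tau$ the shifts are lacunary, so estimates averaged over an interval of shifts, as in \cite{MRT}, do not apply. A direct computation of moments would require quantitative Chowla-type estimates of every order. We show that order two is enough.

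The main idea is that $\Omega(n)$ can be read off from $\Omega(qn)$, and that for a suitable set of multipliers each product $qn$ arises in very many ways. We reveal $\Omega$ on a sparse random set of such products. This makes any bounded number of our events almost independent, yet it gives too little information to predict $\Omega$. Hence the count is conditionally Poisson. A two-point estimate then shows that its parameter is essentially constant. The conditioning is a variant of the pinning lemma of Montanari \cite{Mo} and Raghavendra and Tan \cite{RT}, and the information count resembles the argument of Katz and Trevisan \cite{KT} for locally decodable codes. Entropy was first used for correlations of multiplicative functions by Tao \cite{Tao}.

For $\tau$ we need the two-point estimate at every scale and for shifts near $(\log x)^{\log2}$. Tao and Ter\"av\"ainen \cite{TT} treat shifts up to a small power of $\log x$ at almost all scales, and Guo \cite{Guo} treats larger shifts for the Liouville function, with averaging over scales. OpenAI \cite{OAI} reached all scales for fixed shifts; see \cite{An,WY} for local limit theorems with fixed shifts. None of these covers our case, so we give a proof. It uses the centred operator of Helfgott and Radziwi\l\l\ \cite{HR}, the products of primes of Pilatte \cite{Pi}, and the weighted auxiliary divisors of \cite{OAI}. Our auxiliary divisors have very many prime factors, as in the method described in \cite{Li}. This lets us replace the long trace computations of these papers by a short matrix inequality, Lemma \ref{matrix}.

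Erd\H os, S\'ark\"ozy and Pomerance \cite{ESP} studied coincidences among the numbers $n+f(n)$. Let
\[
G(N)=|\{(n,n'): n+f(n)=n'+f(n'),\ n,n'\le N,\ n\ne n'\}|.
\]

\begin{prop}
We have $\liminf G(N)/N\ge\E\Lambda^2\ge1$.
\end{prop}

\begin{proof}
Apply Theorem \ref{main} and Fatou's lemma to $G(N)\ge\sum_{m\le N}g(m)(g(m)-1)$.
\end{proof}

\section{Lemmas}

From now on $x$ is large, implied constants may depend on $A$ and $Q$, and $e(t)=e^{2\pi it}$. The letters $p$ and $\ell$ denote primes. Put
\[
\Gamma=e^{\sqrt L},
\]
so that $L=\Gamma^{o(1)}$ and $\Gamma=(\log x)^{o(1)}$. For a random matrix $Y$ with operator norm $\|Y\|$ we write $\|Y\|_T=(\E\|Y\|^T)^{1/T}$. Taking a maximum over $e^{O(T)}$ random variables costs only a constant factor in this norm.

\begin{lemma}[Matrix Bernstein inequality]\label{bern}
Let $T\ge2$, and let $Y_i$ be finitely many independent Hermitian random matrices of size at most $e^T$ with $\|Y_i\|\le R$. Then
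\[
\Bigl\|\sum(Y_i-\E Y_i)\Bigr\|_T\ll T^{1/2}\Bigl\|\sum\E Y_i^2\Bigr\|^{1/2}+TR .
\]
If the $Y_i$ are positive semidefinite, then $\|\sum Y_i\|_T\ll\|\sum\E Y_i\|+TR$.
\end{lemma}

\begin{proof}
Integrate the tail bound in \cite[Theorem 1.4]{Tr}. The second claim follows because $Y_i^2\le RY_i$.
\end{proof}

\begin{lemma}[Klurman, Mangerel, Ter\"av\"ainen]\label{kmt}
Let $F$ be multiplicative with $|F|\le1$. Let $Y\ge10$, $qY\le X$, $(\log Y)^{-1/200}\le\varepsilon\le1$ and $q\le X^{\varepsilon^{200}}$. Suppose that for every $w\ge Y^{\varepsilon^2}$ at most $\pi(w)/100$ primes $p\le w$ divide $q$. Then there are a character $\chi$ modulo $q$ and $|t|\le X$ such that
\[
\int_X^{2X}\sum_{\substack{a\bmod q\\(a,q)=1}}\Bigl|\sum_{\substack{u<n\le u+qY\\ n\equiv a\ (q)}}F(n)-\frac{\chi(a)\mathcal M}{\varphi(q)}\int_u^{u+qY}v^{it}\,dv\Bigr|^2du\ll\varepsilon\varphi(q)XY^2,
\]
where $\mathcal M=\frac1{3X}\sum_{n\le3X}F(n)\overline{\chi}(n)n^{-it}$.
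\end{lemma}

\begin{proof}
This is the case of small moduli in the hybrid theorem of \cite[Section 1]{KMT}.
\end{proof}

\begin{lemma}\label{short}
Let $|z|=1$, $|z-1|\ge\frac12L^{-2/5}$, $x\le X\le x^2$ and $1\le q\le(\log x)^A$. For every integer $Y$ with $\exp(\Gamma^{1/3})\le Y\le x^{1/2}$,
\[
\sum_{n\sim X}\Bigl|\frac1Y\sum_{1\le j\le Y}z^{\Omega(n+qj)}\Bigr|^2\ll XL^{-10}.
\]
\end{lemma}

\begin{proof}
Let $\chi$ have modulus at most $q$, and let $|t|\le x^3$. Consider $\sum\chi(p)p^{it-1}$ over $\exp((\log x)^{3/4})<p\le x^{1/2}$. By the Vinogradov--Korobov zero-free region and Siegel's theorem this sum is $O(1)$, unless $\chi$ is principal and $|t|\le1$. In that case the prime number theorem puts it within $O(1)$ of the real segment $[0,L/4]$. Hence
\[
\sum_{p\le x^{1/2}}\frac{1-\operatorname{Re}(\overline z\chi(p)p^{it})}p\ge\frac L4\min(1,1-\operatorname{Re}z)-O(1)\gg L^{1/5}.
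\]
For $d\mid q$, apply Lemma \ref{kmt} with $F=z^\Omega$ and $\varepsilon=L^{-10}$, and with $q/d$, $X/d$ in place of $q$, $X$. By Hal\'asz's theorem $\mathcal M\ll\exp(-cL^{1/5})$, so the main term may be dropped. The remaining inner sum is constant as $u$ moves between consecutive members of the progression. Since $F$ is completely multiplicative, the $n$ with $(n,q)=d$ contribute $\ll L^{-10}X\varphi(q/d)/q+q$. Now sum over $d$.
\end{proof}

\begin{lemma}\label{virtual}
Let $z$ be as in Lemma \ref{short}, $0<|h|\le(\log x)^A$, $c\in\mathbb Z$ and $1\le k\le50$. Let $(P_i,P_i']$, $i\le k$, be disjoint intervals with
\[
\Gamma^{1/2}\le\log P_i\le\Gamma,\qquad L^{-3}\le\log(P_i'/P_i)\le2L^{-3}.
\]
Let $s=p_1\cdots p_k$, where the primes $p_i\in(P_i,P_i']$ are uniform and independent. Then, with $Z=P_1\cdots P_k$ and $X=xZ$,
\[
\sum_{m\sim X}\bigl|\E_s\,e(cs/Q)z^{\Omega(m+hs)}\bigr|^2\ll XL^{-4}.
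\]
\end{lemma}

\begin{proof}
Put $U(\beta)=\E_se(\beta s)$. We claim that $U(\beta)\ll L^{-2}$ unless $q\beta$ is within $Z^{-2/3}$ of an integer for some $1\le q\le L^3$.

Write $l=\log Z$, so that $s$ takes $\gg Zl^{-2k}$ values. Let $C$ be a large constant, and choose a reduced fraction with $q\le Zl^{-C}$ and $|\beta-r/q|\le l^C/(qZ)$. Vinogradov's estimates for sums over primes ($k=1$) and for bilinear sums ($k\ge2$), see \cite[Chapter 13]{IK}, give
\[
U(\beta)\ll l^{2k+4}\bigl(q^{-1/2}+(q/Z)^{1/2}+\exp(-\Gamma^{1/2}/5)\bigr).
\]
This is $O(1/l)$ if $q>l^C$. If $L^3<q\le l^C$, fix all the $p_i$ except the largest; they are coprime to $q$. The Siegel--Walfisz theorem and partial summation then give $U(\beta)\ll1/\varphi(q)+1/l\ll L^{-2}$. This proves the claim.

Let $F=z^\Omega\one_{(X,2X]}$ and $\widehat F(\alpha)=\sum_nF(n)e(-\alpha n)$. Up to $O(|h|Z)$, the sum in the lemma equals
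\[
\int_0^1|\widehat F(\alpha)|^2|U(h\alpha+c/Q)|^2\,d\alpha .
\]
Take $Y=\lfloor Z^{1/2}\rfloor$. By the claim,
\[
|U(h\alpha+c/Q)|^2\ll L^{-4}+\sum_{q\le L^3}\Bigl|\frac1Y\sum_{j\le Y}e(qQ|h|j\alpha)\Bigr|^2 .
\]
By Parseval's identity and Lemma \ref{short}, the integral is $\ll XL^{-4}+L^3XL^{-10}$.
\end{proof}

The next lemma is a form of the Kubilius model.

\begin{lemma}\label{kub}
Let $a_1,\dots,a_H$ be integers and $\mathcal R$ a set of primes $p\le y$. Suppose that $u:=\log x/\log(2Hy)\ge200HL$. Let $N$ be uniform in an arithmetic progression with at least $x^{1/2}$ terms whose difference has no prime factor in $\mathcal R$. Then the joint law of the indicators $\one_{p\mid N+a_i}$, $p\in\mathcal R$, is within $O(e^{-u/5})$ in total variation of the law obtained from independent uniform residues $N\bmod p$.

If the $a_i$ are distinct modulo every $p\in\mathcal R$, then the counts $\sum_{p\in\mathcal R}\one_{p\mid N+a_i}$ are jointly within $O(e^{-u/5}+H^2/\min\mathcal R)$ of independent Poisson variables of mean $\sum_{p\in\mathcal R}1/p$.
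\end{lemma}

\begin{proof}
Consider the distinct congruences among $N\equiv-a_i\pmod p$. Let $\mathcal X$ be the set of those which hold, and let $\mathcal X'$ be the same set in the model. For every set $\mathcal A$,
\[
|\PP(\mathcal A\subset\mathcal X)-\PP(\mathcal A\subset\mathcal X')|\le x^{-1/2}.
\]
Put $K=\lfloor u/4\rfloor$. For $|\mathcal B|<K$, the Bonferroni inequalities give
\[
\Bigl|\PP(\mathcal X=\mathcal B)-\sum_{\substack{\mathcal A\supset\mathcal B\\|\mathcal A|<K}}(-1)^{|\mathcal A\setminus\mathcal B|}\PP(\mathcal A\subset\mathcal X)\Bigr|\le\sum_{\substack{\mathcal A\supset\mathcal B\\|\mathcal A|=K}}\PP(\mathcal A\subset\mathcal X),
\]
and $\PP(|\mathcal X|\ge K)\le\sum_{|\mathcal A|=K}\PP(\mathcal A\subset\mathcal X)$. The same holds for $\mathcal X'$, for which the last sum is at most $(2HL)^K/K!$. Summing over $\mathcal B$, we find that the distance is
\[
\ll(4HL)^K/K!+(2Hy)^Kx^{-1/2}\ll e^{-u/5}.
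\]
For the second claim, note that in the model the $H$ indicators belonging to $p$ are within $O(H^2/p^2)$ of independent Poisson variables of mean $1/p$.
\end{proof}

Let $E_{p,r}$ be the projection of $\mathbb C^H$ onto the coordinates $i\equiv r\pmod p$. Put $E_p=E_{p,r_p}$, where the residues $r_p$ are uniform and independent. The point of the next lemma is that, unlike Lemma \ref{bern}, it loses no power of $T$. Its decoupling step is familiar from the theory of random submatrices \cite{RV}.

\begin{lemma}\label{matrix}
Fix $k\ge1$ and let $T\ge\max(2,\log 2H)$. Let $\mathcal P_1,\dots,\mathcal P_k$ be disjoint sets of primes in $[T^{40},e^T]$ with $1\le V_i:=\sum_{p\in\mathcal P_i}1/p\le T$. For each $d=p_1\cdots p_k$, $p_i\in\mathcal P_i$, let $B_d$ be a deterministic $H\times H$ matrix with $\|B_d\|\le1$. Suppose that for all $p\in\bigcup\mathcal P_i$ and all $r$:

(i) if $p\mid d$, then $B_d$ commutes with $E_{p,r}$;

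(ii) if $p\nmid d$, then $\|E_{p,r}B_d\|,\ \|B_dE_{p,r}\|\le T^{-40-k}$.

\noindent Then
\[
\Bigl\|\sum_d\prod_{p\mid d}\Bigl(E_p-\frac1p\Bigr)B_d\Bigr\|_T\ll_k(V_1\cdots V_k)^{1/2}.
\]
\end{lemma}

\begin{proof}
Replacing $B_d$ by $\left(\begin{smallmatrix}0&B_d\\B_d^*&0\end{smallmatrix}\right)$ and $E_{p,r}$ by $E_{p,r}\oplus E_{p,r}$, we may assume that $B_d$ is Hermitian.

First let $k=1$ and $V=V_1$. With $|B_p|=(B_p^2)^{1/2}$, put
\[
B=\sum_pE_pB_p,\qquad P_p=E_p|B_p|,\qquad P=\sum_pP_p .
\]
We must bound $B-\E B$. Let $\delta=T^{-6}$, let $\Pi$ be the spectral projection of $\E P=\sum|B_p|/p$ onto the eigenvalues greater than $\delta$, and let $\Pi'=1-\Pi$. The matrices $|B_p|$ also satisfy (i) and (ii). So for all $p$ and $r$,
\begin{equation}\label{deloc}
\|E_{p,r}\Pi\|\le\delta^{-1}\|E_{p,r}\,\E P\|\le\delta^{-1}(T^{-41}V+1/p)\le T^{-32}.
\end{equation}
Hence $\Pi E_pB_p\Pi$ and $\Pi P_p\Pi$ have norm at most $T^{-64}$, and their squares are at most $T^{-64}\Pi E_p\Pi$. Lemma \ref{bern} gives
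\begin{equation}\label{major}
\|\Pi(B-\E B)\Pi\|_T\ll1,\qquad\|\Pi P\Pi\|_T\ll V.
\end{equation}

Put $Y_p=\Pi'P_p\Pi'$ and $Y=\sum Y_p$. We claim that $\|Y\|_T\ll1$. We have $0\le Y_p\le1$ and $\|\E Y\|\le\delta$. By (ii) and \eqref{deloc}, for $p\ne p'$ and all values of the residues,
\[
\|Y_p^{1/2}Y_{p'}Y_p^{1/2}\|\le\|Y_pY_{p'}\|\le\|P_pP_{p'}\|+\|P_p\Pi\|\le2T^{-32}.
\]
Split $\mathcal P_1$ into two parts, and let $Y'$ and $Y''$ be the corresponding parts of $Y$. Lemma \ref{bern} gives $\|Y'\|_{2T},\|Y''\|_{2T}\ll T$. For $p$ in the second part and a fixed value of $r_p$, it also gives $\|Y_p^{1/2}Y'Y_p^{1/2}\|_{2T}\ll\delta$. Let $R$ be the maximum of
\[
\|Y_p^{1/2}Y'Y_p^{1/2}\|=\|(Y')^{1/2}Y_p(Y')^{1/2}\|
\]
over these $p$ and $r_p$, so that $\|R\|_{2T}\ll\delta$. Applying Lemma \ref{bern} conditionally on $Y'$, we get
\[
\|(Y')^{1/2}Y''(Y')^{1/2}\|_{2T}\ll\delta\|Y'\|_{2T}+T\|R\|_{2T}\ll\delta T.
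\]
Since $\|Y'Y''\|^2\le\|Y'\|\,\|Y''\|\,\|(Y')^{1/2}Y''(Y')^{1/2}\|$, H\"older's inequality gives $\|Y'Y''\|_T\ll(\delta T^3)^{1/2}\ll1$. Now $Y^2-\sum Y_p^2$ is four times the average of $Y'Y''$ over all splittings, and $\sum Y_p^2\le Y$. So $\|Y\|^2-\|Y\|$ is at most four times the average of $\|Y'Y''\|$, and the claim follows.

By the Cauchy--Schwarz inequality, $|\langle Bu,v\rangle|^2\le\langle Pu,u\rangle\langle Pv,v\rangle$. Together with \eqref{major} and the claim, this gives $\|\Pi'B\Pi'\|_T\ll1$ and $\|\Pi'B\Pi\|_T\ll V^{1/2}$. The same bounds hold for $\E B$ by convexity. With \eqref{major}, this settles the case $k=1$.

For $k\ge2$, write the sum as $\sum_{p\in\mathcal P_1}(E_p-1/p)M_p$, where $M_p$ depends only on the residues for $\mathcal P_2,\dots,\mathcal P_k$. Condition on these, and apply the case $k=1$ to $M_p/R'$, where
\[
R'=\max_p\|M_p\|+T^{41}\max_{p'\ne p,\,r}\|E_{p',r}M_p\|
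\]
and $p,p'\in\mathcal P_1$. By induction, the first term has $\|\cdot\|_T$-norm $\ll(V_2\cdots V_k)^{1/2}$. For the second term, note that if matrices $C_p$ commute with $E_p$, then by Cauchy--Schwarz
\[
\Bigl\|\sum_{p\in\mathcal P_i}(E_p-1/p)C_p\Bigr\|\le\Bigl(\Bigl\|\sum_{p\in\mathcal P_i}E_p\Bigr\|+V_i\Bigr)\max_p\|C_p\|.
\]
The factors in brackets are independent for different $i$, and have $\|\cdot\|_T$-norm $O(T)$ by Lemma \ref{bern}. Using this inequality $k-1$ times and then (ii), we see that the second term has norm $\ll T^{41}T^{k-1}T^{-40-k}=1$.
\end{proof}

We shall use the following random multipliers twice. Given a finite set of primes $\mathcal Q$ and $\kappa>1$, put
\[
M_0=\prod_{\ell\in\mathcal Q}\ell,\quad n^*=(n,M_0),\quad S=\prod_{\ell\in\mathcal Q}\Bigl(1+\frac\kappa\ell\Bigr),\quad\nu(q)=\frac{\kappa^{\omega(q)}}{qS}\quad(q\mid M_0).
\]
Choose $q$ with probability $\nu(q)$, and then a uniform multiple $n$ of $q$ modulo $M_0$. We call $(q,n)$ a \emph{random pair}, and put $u=n^*/q$. Different primes behave independently, and
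\begin{equation}\label{pair}
\PP(\ell\text{ divides }q)=\frac\kappa{\ell+\kappa},\qquad\PP(\ell\text{ divides }u)=\frac1{\ell+\kappa}.
\end{equation}
Given $n$, each divisor $q$ of $n^*$ has probability $\kappa^{\omega(q)}(1+\kappa)^{-\omega(n^*)}\le\kappa^{-\omega(u)}$.

\begin{lemma}\label{mult}
Let $\kappa=L^{0.01}$ and $\mathcal Q=\{\ell:\kappa<\log\ell\le\kappa^2\}$. There are a set $\mathcal D$ of divisors of $M_0$, an integer $D$, and numbers $K$ and $\gamma=o(1)$ with the following properties.

(i) $K\le D\le\exp(L^{0.04})$ and $\log K/\log L\to\infty$.

(ii) All $q\in\mathcal D$ have the same number of prime factors, and $q=(1+o(1))D$.

(iii) Let $\Delta(n)=|\{q\in\mathcal D:q\mid n\}|$. Then $K\le\Delta(n)\le K^{1+\gamma}$ for a proportion $1-o(1)$ of the pairs $(q,n\bmod M_0)$ with $q\in\mathcal D$ and $q\mid n$.
\end{lemma}

\begin{proof}
Sort the divisors $q$ of $M_0$ into classes according to $\omega(q)$ and $\lfloor\kappa\log q\rfloor$. For a random pair, let $\Delta$ be the number of divisors of $n^*$ in the class of $q$. Put $l=\log\kappa$. By \eqref{pair} and Chebyshev's inequality, with probability $1-o(1)$ we have $|\omega(u)-l|\le l^{2/3}$ and $\omega(q)\le2\kappa l$. In that case $\log q\le L^{0.04}$ and
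\[
\Delta\le\binom{\omega(n^*)}{\omega(u)}\le(3\kappa l)^{\omega(u)}=\kappa^{(1+o(1))l}.
\]
Given $n$, the divisors with $\omega(u)\le2l$ lie in at most $\kappa^4$ classes. So with probability $1-o(1)$ the class of $q$ has conditional probability at least $\kappa^{-5}$. Each of its members has conditional probability at most $\kappa^{-\omega(u)}$, and therefore
\[
\Delta\ge\kappa^{\omega(u)-5}\ge K:=\kappa^{l-l^{2/3}-5}.
\]
Take for $\mathcal D$ a class within which all this holds with conditional probability $1-o(1)$, and for $D$ its least element. Within a class the random pair is uniform, and $K\le|\mathcal D|\le D$.
\end{proof}

\section{Main results}

We begin with the two-point estimate.

\begin{prop}\label{corr}
Let $|z_1|=|z_2|=1$, $\max_i|z_i-1|\ge\frac12L^{-2/5}$ and $0<|h|\le(\log x)^A$. Then
\[
\sum_{\substack{m\sim x\\ m\equiv a\ (Q)}}z_1^{\Omega(m)}z_2^{\Omega(m+h)}\ll xL^{-2}.
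\]
\end{prop}

\begin{proof}
By symmetry we may assume that $|z_2-1|\ge\frac12L^{-2/5}$. Put
\[
\psi_s(m)=(z_1z_2)^{-\Omega(s)}\one_{m\equiv as\ (Q)},\qquad F_s(m)=\psi_s(m)z_1^{\Omega(m)}z_2^{\Omega(m+hs)},
\]
and $C(s)=\frac1{xs}\sum_{m\sim xs}F_s(m)$. We have $F_{ts}(tm)=F_s(m)$ whenever $(t,Q)=1$, and we must bound $C(1)$.

\emph{Step 1: centring.} For $1\le i\le50$ let
\[
\mathcal P_i=\{p:\Gamma^{(49+i)/100}<\log p\le\Gamma^{(50+i)/100}\}.
\]
Let $d$ run over the products $p_1\cdots p_{50}$ with $p_i\in\mathcal P_i$, so that $V:=\sum_d1/d\asymp L^{25}$. We claim that
\begin{equation}\label{sigma}
\Sigma:=\sum_d\frac1d\sum_{s\mid d}\mu(s)C(s)=VC(1)+O(VL^{-2}).
\end{equation}
Indeed, $\Sigma/V-C(1)$ is a signed sum, over nonempty $I\subset\{1,\dots,50\}$, of averages of $C(s)$ over $s=\prod_{i\in I}p_i$ with weight $1/s$. Split each $\mathcal P_i$ into intervals as in Lemma \ref{virtual}. At a cost $O(L^{-3})$, the weight and the range of $m$ can be made constant on each product of intervals. Now detect $m\equiv as\pmod Q$ by additive characters, and apply Cauchy--Schwarz and Lemma \ref{virtual}. This proves \eqref{sigma}, and it remains to show that $\Sigma\ll VL^{-2}$.

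\emph{Step 2: multipliers.} Use the random pairs with $\kappa=\Gamma^3$ and $\mathcal Q=\mathcal Q_1\cup\mathcal Q_2$, where
\[
\mathcal Q_1=\{\ell:\Gamma^{1/8}<\log\ell\le\Gamma^{1/4}\},\qquad\mathcal Q_2=\{\ell:\Gamma^2<\log\ell\le L^3\Gamma^2\}.
\]
The sets $\mathcal P_i$ and $\mathcal Q$ are disjoint, and none of their primes divides $hQ$. Call $(q,n)$ \emph{good} if

(a) $q\mid n^*$ and $\log q\le\Gamma^6$;

(b) $u=n^*/q$ has at most $L$ prime factors, of which at least $500$ lie in $\mathcal Q_1$ and at least one lies in $\mathcal Q_2$;

(c) for every real $t$, at most $L\Gamma$ primes $\ell\in\mathcal Q_2$ with $t\le\log\ell\le t+1$ divide $n$.

A random pair is good with probability $1-O(L^{-3})$. For (a), note that $\E\log q\ll L^3\Gamma^5$. For (b), the expected numbers of prime factors of $u$ in $\mathcal Q_1$ and $\mathcal Q_2$ are $\sqrt L/8+o(1)$ and $3\log L+o(1)$. For (c), each of the $O(L^3\Gamma^2)$ relevant intervals with integer $t$ has expected count $O(\Gamma)$. Markov's and Chernoff's inequalities give the assertion.

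Put $X_j=x\exp(jL^{-3})$. For $j=\lfloor L^3\log(qd)\rfloor$, expanding the product below and substituting $n=qdm/s$ gives
\[
\frac q{X_j}\sum_{\substack{n\sim X_j\\q\mid n}}\prod_{p\mid d}\Bigl(\one_{p\mid n}-\frac1p\Bigr)F_{qd}(n)=\frac1d\sum_{s\mid d}\mu(s)C(s)+O\Bigl(\frac1{dL^3}\Bigr).
\]
Multiply by $\nu(q)$ and sum over $q$ and $d$. Then delete the terms in which $(q,n)$ or $(q,n+hqd)$ is not good. After the same substitution, goodness depends only on $q$ and on the primes of $\mathcal Q$ which divide $m$ or $m+hs$. So by Lemma \ref{kub} the deleted terms contribute $O(VL^{-3})$. Thus $\Sigma=\sum_j\Sigma_j+O(VL^{-3})$, where $0\le j\le2L^3\Gamma^6$ and
\[
\Sigma_j=\frac1{X_j}\sum_{n\sim X_j}\ \sideset{}{'}\sum_{q,d}\frac{\kappa^{\omega(q)}}S\prod_{p\mid d}\Bigl(\one_{p\mid n}-\frac1p\Bigr)F_{qd}(n).
\]
The dash means that $\lfloor L^3\log(qd)\rfloor=j$ and that $(q,n)$ and $(q,n+hqd)$ are good.

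\emph{Step 3: matrices.} Put $w_j(n)=S^{-1}(1+\kappa)^{\omega(n^*)}$ if $|\log n^*-jL^{-3}|\le L^5\Gamma^2$, and $w_j(n)=0$ otherwise. By (b), $w_j$ is nonzero at $n$ and at $n+hqd$ in every term of $\Sigma_j$.

Let $H=\lfloor\exp(\Gamma^7)\rfloor$ and $T=2\lfloor\Gamma^8/2\rfloor$. Fix $j$, take $N\sim X_j$ uniformly, and put $n_i=N+hi$ for $1\le i\le H$. Define $H\times H$ matrices $B_d$ by
\[
B_d(i,i+qd)=\frac{\kappa^{\omega(q)}\psi_{qd}(n_i)}{S\sqrt{w_j(n_i)w_j(n_{i+qd})}}
\]
when $n_i,q,d$ satisfy the dashed conditions; all other entries are zero. Let $E_p$ now be the projection onto $\{i:p\mid n_i\}$, and let $M=\sum_d\prod_{p\mid d}(E_p-1/p)B_d$. Evaluate $H^{-1}M$ as a bilinear form on the vectors $\sqrt{w_j(n_i)}\,z_1^{\Omega(n_i)}$ and $\sqrt{w_j(n_i)}\,z_2^{\Omega(n_i)}$, and average over $N$. We obtain $\Sigma_j$, apart from boundary terms of size $\exp(O(\Gamma^6))(1/H+|h|H/x)$. Hence
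\begin{equation}\label{form}
|\Sigma_j|\le\E\Bigl(\|M\|\,\frac1H\sum_iw_j(n_i)\Bigr)+O(e^{-\Gamma}).
\end{equation}

We need two estimates for the sum of $\kappa^{\omega(q)}(1+\kappa)^{-\omega(n^*)}$ over $q$ with $(q,n)$ good, where $n$ is fixed. The sum over all $q\mid n^*$ equals $1$.

First, if $\log q$ is confined to an interval of length $1$, the sum is at most $\rho:=L\Gamma^{-2}$. Indeed, multiply $q$ by a prime $\ell\in\mathcal Q_2$ dividing $u$. This multiplies the weight by $\kappa$, and by (c) each product arises at most $L\Gamma$ times.

Second, if $q$ is confined to one residue class modulo a prime $p\in\bigcup\mathcal P_i$, the sum is at most $\kappa^{-500}$. Indeed, multiply $q$ by a product $v$ of $500$ primes of $\mathcal Q_1$ dividing $u$. The number $qv$ determines $v$ modulo $p$, and hence determines $v$, because $v<p$.

These estimates apply to both rows and columns of $B_d$. If $p\nmid d$, then fixing one of $i$, $i+qd$ and the residue of the other modulo $p$ fixes $q$ modulo $p$. So the Schur test with weights $\sqrt{w_j(n_i)}$ gives
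\[
\|B_d\|\le\rho,\qquad\|E_{p,r}B_d\|,\ \|B_dE_{p,r}\|\le\kappa^{-250}\le\rho T^{-90}\quad(p\nmid d).
\]
For $p\mid d$, the matrix $B_d$ commutes with $E_{p,r}$.

\emph{Step 4: the norm of $M$.} Fix $N\bmod Q$. Suppose for a moment that the residues of $N$ modulo the primes of $\mathcal Q$ and $\bigcup\mathcal P_i$ were independent and uniform. The matrices $B_d$ depend only on the former, so Lemma \ref{matrix} would give $\|M\|_T\ll\rho V^{1/2}$.

To transfer this bound, use $\|M\|^T\le\operatorname{tr}(M^*M)^{T/2}\le H\|M\|^T$. The trace is a sum of $H^T$ products of $T$ entries of $M$. Each entry has modulus at most $1$, since $qd$ determines $d$. Each product depends only on which of our primes divide at most $T$ of the numbers $n_i$. By Lemma \ref{kub}, its expectation differs from that in the model by $O(\exp(-\sqrt{\log x}))$. Since $T\log H=(\log x)^{o(1)}$, the bound $\|M\|_T\ll\rho V^{1/2}$ holds for the actual $N$.

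Hence $\|M\|\ll\rho V^{1/2}$ outside an event of probability $e^{-T}$. That event contributes $O(e^{-\Gamma})$ to \eqref{form}, because $\|M\|\le H$ and $w_j\le\exp(3\Gamma^6)$. The function $S^{-1}(1+\kappa)^{\omega(n^*)}$ has mean $1$ modulo $M_0$, and each value of $n^*$ lies in the support of $O(L^8\Gamma^2)$ of the $w_j$. Using Lemma \ref{kub} once more, we get
\[
\sum_j|\Sigma_j|\ll\rho V^{1/2}L^8\Gamma^2=L^9V^{1/2}\ll VL^{-3}.
\]
Together with \eqref{sigma}, this proves the proposition.
\end{proof}

We pass to a local limit theorem by Fourier inversion, as in \cite{TT}.

\begin{theorem}\label{llt}
Let $m$ be uniform among the integers $m\sim x$ with $m\equiv a\pmod Q$. Uniformly for $k,k'\ge0$ and $0<|h|\le(\log x)^A$,
\begin{align*}
\PP(\Omega(m)=k)&=\varpi(k)+O(L^{-3/4}),\\
\PP(\Omega(m)=k,\ \Omega(m+h)=k')&=\varpi(k)\varpi(k')+O(L^{-7/6}).
\end{align*}
\end{theorem}

\begin{proof}
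For $\theta_1,\theta_2\in[-\pi,\pi]$ we compare
\[
\E\exp(i\theta_1\Omega(m)+i\theta_2\Omega(m+h))\quad\text{and}\quad\exp(L(e^{i\theta_1}+e^{i\theta_2}-2)).
\]
If $\max|\theta_i|\ge L^{-2/5}$, both are $O(L^{-2})$, the first by Proposition \ref{corr}. Otherwise, let $R(n)$ count the primes in $(e^{L^2},x^{1/L^2}]$ which divide $n$. The non-negative function $\Omega-R$ has mean $O(\log L)$ at $m$ and at $m+h$. By Lemma \ref{kub}, $R(m)$ and $R(m+h)$ are within $O(e^{-L})$ of independent Poisson variables of mean $L+O(\log L)$. So the two expressions differ by $O(L^{-2/5}\log L)$. Fourier inversion, in one variable with $\theta_2=0$ and then in two variables, gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poisson}]
Only $o(x)$ integers $n\le3x$ have $|\Omega(n)-L|>L^{0.55}$, and each $n$ satisfies $\Omega(n)=k_i$ for at most $A$ indices. Discarding the indices with $|k_i-L|>L^{0.55}$ therefore changes both sides by $o(1)$. So we may assume that $J\ll L^{0.55}$. Note also that $\lambda\le A$.

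Fix an integer $r>j+1$, and take $M_0,\mathcal D,D,K,\gamma,\Delta$ from Lemma \ref{mult}. Let $\omega_0$ be the common value of $\Omega$ on $\mathcal D$. Call a quantity \emph{negligible} if it is $O(L^{-C})$ for every fixed $C$. Any fixed negative power of $K$ or $D$ is negligible.

\emph{Step 1: the probability space.} The sets
\[
W_t=\Bigl\{\sum_ia_ih_i:a_i\in\mathbb Z,\ |a_i|\le2Dt\Bigr\}
\]
satisfy $|W_{D^2}|\le(5D^3)^J<(1+1/D)^{D^2}$. So $|W_{t+1}|\le(1+1/D)|W_t|$ for some $t<D^2$. Put $W=W_t$. Then $|W|\le H:=\exp(L^{0.6})$, and all elements of $W$ are $O((\log x)^{A+1})$.

Let $M=QM_0$, which is $x^{o(1)}$. Take an interval $\mathcal N$ of integers, with length divisible by $M$ and endpoints $(1+o(1))Dx$ and $(2+o(1))Dx$, such that $x<(N+v)/q\le2x$ for all $N\in\mathcal N$, $v\in W$, $q\in\mathcal D$. Choose $(N,v,q)$ uniformly among the triples in $\mathcal N\times W\times\mathcal D$ with $q\mid N+v$, and put
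\[
m=(N+v)/q,\qquad\sigma=N\bmod M,\qquad v_i=v-qh_i .
\]
We record three properties of this space.

(A) Given $v$ and $q$, the integer $m$ is uniform in a subinterval of $(x,2x]$ of length $(1-o(1))x$. So its law is at most $1+o(1)$ times the uniform law on $(x,2x]$, and it suffices to prove the theorem for this $m$, conditioned on $m\equiv a\pmod Q$.

(B) The variable $v$ is uniform in $W$ and independent of $q$. By the choice of $W$, the law of $(N,v_i,q)$ is within $O(1/D)$ of the law of $(N,v,q)$ in total variation. This substitution replaces $m$ by $m-h_i$.

(C) Given $\sigma$, the integer $N$ is uniform in its residue class in $\mathcal N$ and is independent of $(v,q)$. The point $v$ has probability $\alpha_v=\Delta(\sigma+v)/n_\sigma$, where $n_\sigma=\sum_{w\in W}\Delta(\sigma+w)$. Given $\sigma$ and $v$, the multiplier $q$ is uniform among $\Delta(\sigma+v)$ values.

Let $\mathcal S=\{w\in W:K\le\Delta(\sigma+w)\le K^{1+\gamma}\}$, a set depending on $\sigma$. By Lemma \ref{mult} and the definitions,
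\begin{equation}\label{S}
\PP(v\notin\mathcal S)=o(1),\qquad|\mathcal S|\le n_\sigma/K,\qquad\max_{w\in\mathcal S}\alpha_w\le K^{1+\gamma}/n_\sigma .
\end{equation}
Put $\xi_w=\Omega(N+w)$, which takes at most $e^{2L}$ values. Then $\Omega(m-h_i)=\xi_{v_i}-\omega_0$. Let $X_i$ be the indicator of the event that $v_i\in\mathcal S$ and $\Omega(m-h_i)=k_i$. By (B) and \eqref{S},
\begin{equation}\label{loss}
\sum_i\PP(v_i\notin\mathcal S,\ \Omega(m-h_i)=k_i)\le A\,\PP(v\notin\mathcal S)+O(J/D)=o(1).
\]
So it suffices to study $X=\sum_iX_i$.

\emph{Step 2: conditional independence.} Put
\[
\delta=K^{-1/(2r)},\qquad t_0=\lceil K^{1/(4r)}\rceil,\qquad\varepsilon=K^{-1/(8r)}.
\]
Given $\sigma$, and independently of everything else, draw independent samples from $\mathcal S$, each containing every point independently with probability $\delta$. Let $U_t$ be the union of the first $t$ samples.

For fixed $\sigma$, $v$ and $U$, let $\mathcal H(v,U)$ be the conditional entropy of $\xi_v$ given $(\xi_w)_{w\in U}$, where only $N$ is random. It lies in $[0,2L]$ and does not increase when $U$ grows. So for some $0\le t<t_0$,
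\begin{equation}\label{drop}
\E\bigl(\mathcal H(v,U_t)-\mathcal H(v,U_{t+1})\bigr)\le2L/t_0 .
\end{equation}
Put $U=U_t$ and $Z=(\xi_w)_{w\in U}$. Let $\mathcal F$ be the algebra of events generated by $\sigma,v,q,U,Z$, and let $\mu_i=\E(X_i\mid\mathcal F)$. We claim that for distinct $i_1,\dots,i_s$ with $s\le r$,
\begin{equation}\label{indep}
\E\bigl|\E(X_{i_1}\cdots X_{i_s}\mid\mathcal F)-\mu_{i_1}\cdots\mu_{i_s}\bigr|\quad\text{is negligible.}
\end{equation}

Let $s\ge2$ and $T_q=\{v+q(h_{i_1}-h_{i_l}):2\le l\le s\}$. Given $\sigma,v,U$, call a possible value of $q$ \emph{dependent} if $\{v\}\cup T_q\subset\mathcal S$ and
\[
\mathcal H(v,U)-\mathcal H(v,U\cup T_q)>\varepsilon .
\]
Suppose that at least $\varepsilon K$ values are dependent. Since the $h_i$ are distinct, each $T_q$ meets at most $r^2$ of the sets $T_{q'}$. So at least $\varepsilon K/r^2$ dependent values have pairwise disjoint sets $T_q$. Each of these sets lies in the next sample with probability at least $\delta^r=K^{-1/2}$, independently. Hence with probability at least $1/2$ one of them does, and then the entropy drops by more than $\varepsilon$. By \eqref{drop}, our supposition has probability at most $4L/(\varepsilon t_0)$. When it fails, $q$ is dependent with conditional probability at most $\varepsilon$, by (C). So the probability that $q$ is dependent is negligible.

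By (B), the same is true with $v_{i_1}$ in place of $v$. Thus, outside an event of negligible probability, one of two things happens. Either some $v_{i_l}$ is not in $\mathcal S$, so that $X_{i_l}=\mu_{i_l}=0$. Or the conditional mutual information of $\xi_{v_{i_1}}$ and $(\xi_{v_{i_l}})_{l\ge2}$ given $Z$ is at most $\varepsilon$. By Pinsker's inequality,
\[
\E\bigl|\E(X_{i_1}\cdots X_{i_s}\mid\mathcal F)-\mu_{i_1}\E(X_{i_2}\cdots X_{i_s}\mid\mathcal F)\bigr|
\]
is negligible. Now \eqref{indep} follows by induction on $s$.

\emph{Step 3: $Z$ does not predict $\Omega$.} We show that
\begin{equation}\label{atoms}
\sum_i\E\mu_i^2=o(1).
\end{equation}
Given $\sigma$ and $U$, let $\phi_w(z)$ be a most likely value of $\xi_w$ when $Z=z$. The sum of the squares of a probability vector is at most its largest entry. So by (B),
\[
\sum_i\E\mu_i^2\le A\,\PP\bigl(v\in\mathcal S,\ \xi_v=\phi_v(Z)\bigr)+o(1).
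\]
Let $R(n)$ count the primes in $(e^{L^2},x^{1/H^2}]$ which divide $n$. None of these primes divides $M$, so $\xi_v-R(N+v)=\omega_0+\Omega(m)-R(m)$. The other primes up to $2x$ have reciprocal sum $O(L^{0.6})$. By (A) and the Tur\'an--Kubilius inequality, there is a number $c_x$ such that $|\xi_v-R(N+v)-c_x|\le L^{0.4}$ with probability $1-o(1)$. By (C), it is now enough to show that
\begin{equation}\label{max}
\max_z\sum_{w\in\mathcal S}\alpha_w\one\bigl\{|R(N+w)+c_x-\phi_w(z)|\le L^{0.4}\bigr\}
\end{equation}
has expectation $o(1)$.

Fix $\sigma$ and $U$. By Lemma \ref{kub}, at a cost $o(1)$ we may replace the $R(N+w)$, $w\in W$, by independent Poisson variables of mean $(1+o(1))L$. For each $z$ the sum in \eqref{max} then has independent terms and mean $O(L^{-0.1})$. There are at most $e^{2L|U|}$ values of $z$. So Hoeffding's lemma bounds the expected maximum by
\[
O(L^{-0.1})+\Bigl(L|U|\sum_{w\in\mathcal S}\alpha_w^2\Bigr)^{1/2}.
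\]
Given $\sigma$, the mean of $|U|$ is at most $t_0\delta|\mathcal S|$. By \eqref{S}, the mean of the last term is at most $(Lt_0\delta K^\gamma)^{1/2}=o(1)$. This proves \eqref{atoms}.

\emph{Step 4: the parameter.} By (B),
\[
\sum_i\PP\bigl(\Omega(m-h_i)=k_i,\ m\equiv a\ (Q)\bigr)=\E\sum_i\one\{\Omega(m)=k_i,\ m\equiv a-h_i\ (Q)\}+o(1).
\]
The last sum is at most $A$, so by (A) we may take $m$ uniform in $(x,2x]$ there. By Theorem \ref{llt}, the result is $\lambda/Q+o(1)$.

From now on we condition on the event $m\equiv a\pmod Q$. It belongs to $\mathcal F$ and has probability $1/Q+o(1)$, so \eqref{loss}, \eqref{indep} and \eqref{atoms} remain true. Put $\lambda^*=\sum_i\mu_i$. The last computation and \eqref{loss} give $\E\lambda^*=\lambda+o(1)$. By \eqref{indep}, \eqref{atoms}, (A) and Theorem \ref{llt},
\[
\E(\lambda^*)^2=\sum_{i\ne i'}\E X_iX_{i'}+o(1)\le\lambda^2+O(J^2L^{-7/6})+o(1)=\lambda^2+o(1).
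\]
Hence $\lambda^*-\lambda\to0$ in probability. By \eqref{indep} and \eqref{atoms} it follows that, for each $s\le r$,
\[
\E\Bigl(\binom Xs\Bigm|\mathcal F\Bigr)-\frac{\lambda^s}{s!}\to0\quad\text{in probability.}
\]
Every non-negative integer $X$ satisfies the Bonferroni inequality
\[
\Bigl|\one_{X=j}-\sum_{s=j}^{r-1}(-1)^{s-j}\binom sj\binom Xs\Bigr|\le\binom rj\binom Xr .
\]
Take its conditional expectation given $\mathcal F$, and compare with the same inequality for a Poisson variable of mean $\lambda$. Conditional probabilities are bounded, so we obtain
\[
\Bigl|\PP(X=j)-e^{-\lambda}\frac{\lambda^j}{j!}\Bigr|\le2\binom rj\frac{A^r}{r!}+o(1).
\]
Since $r$ can be taken arbitrarily large, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $y$ and put $Q=Q_y$. For $m\sim x$, let $g_y(m)$ be the number of pairs $(c,k)$ with
\[
c\ne0,\qquad L/2\le k\le2L,\qquad c_y(m-cb^k)=c,\qquad\Omega(m-cb^k)=k,
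\]
where $c$ runs over the values of $c_y$. Call $n\le2x$ exceptional if $c_y(n)=0$, or $p^2\mid n$ for some $p>y$, or $\Omega(n)\notin[L/2,2L]$. There are $O(x/y)+o(x)$ such $n$, with an absolute implied constant. All other $n$ satisfy $f(n)=c_y(n)b^{\Omega(n)}$. Each exceptional $n$ affects at most one value of $g$ and one value of $g_y$. So $g(m)=g_y(m)$ for all but $O(x/y)+o(x)$ integers $m\sim x$.

Let $m\equiv a\pmod Q$. The condition $c_y(m-cb^k)=c$ selects a family of pairs $(c,k)$ which depends only on $a$ and $x$. Their shifts $h=cb^k$ are distinct, because $h$ determines $c=c_y(a-h)$ and then $k$. They are $O_{f,y}((\log x)^{2\log b})$, and each $k$ occurs $O_y(1)$ times. So Theorem \ref{poisson} applies to $g_y(m)$. The weights $\varpi(k)$ equidistribute modulo any fixed integer, so $\lambda\to\Lambda_y(a)$. Averaging over $a$, we get
\[
\frac1x|\{m\sim x:g(m)=j\}|=\E\frac{e^{-\Lambda_y}\Lambda_y^j}{j!}+O(1/y)+o(1).
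\]
Let $x\to\infty$ and then $y\to\infty$, and sum over dyadic intervals. This gives the stated densities. They are positive because $\E\Lambda=1$, and Jensen's inequality gives $\delta_f\ge1/e$.

Finally let $f=\tau$. We use the bias modulo $3$, as in \cite{GIL}. For a random $n\in\widehat{\mathbb Z}$, let $\mathcal E$ be the event that $v_p(n)\not\equiv2\pmod3$ for all $p$; for an ordinary integer this means $3\nmid\tau(n)$. Since $\PP(v_p(n)\equiv2\ (3))=1/(p^2+p+1)$, we have
\[
\PP(\mathcal E)=\beta:=\frac{\zeta(3)}{\zeta(2)},\qquad\PP(\mathcal E,\ 3\nmid n)=\frac23\cdot\frac{13}{12}\beta=\frac{13\beta}{18},\qquad\PP(\mathcal E,\ 3\mid n)=\frac{5\beta}{18}.
\]
If $3$ divides the numerator of $c$, then $c2^k\equiv0\pmod3$ for large $k$. Otherwise $c2^k$ alternates between the two nonzero residues. Substituting $m=n+c2^k$ in the definition of $\Lambda_y$ and letting $y\to\infty$, we obtain
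\[
\E(\Lambda\one_{3\mid m})=\Bigl(\frac13-\frac{5\beta}{18}\Bigr)+\frac12\cdot\frac{13\beta}{18}=\frac13\Bigl(1+\frac\beta4\Bigr).
\]
So $\Lambda$ has mean $1+\beta/4$ on the multiples of $3$, and mean $1-\beta/8$ on their complement. Jensen's inequality on these two sets gives
\[
\delta_\tau\ge\tfrac13e^{-1-\beta/4}+\tfrac23e^{-1+\beta/8}>0.3708 .\qedhere
\]
\end{proof}

\end{document}
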